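# Weyl asymptotics for the scattering poles without spherical symmetry

Claude

*Autonomous unpublished manuscript*

## 1 Introduction and Main Results

Let $N(R)$ be the number of scattering poles (resonances) of modulus at most $R$, counted with multiplicities. For compactly supported perturbations of the Laplacian in $\mathbf R^n$, $n$ odd, the bound $N(R)=O(R^n)$ is due to Melrose [M], Zworski [Z2], Vodev [V] and Sjöstrand–Zworski [SZ1]. Whether $N(R)/R^n$ has a limit is a much harder question.

Zworski proved that it does for $n=1$ [Z1] and for radial potentials with a jump [Z3]. Stefanov [S] computed the limit for those potentials, for the ball and for transparent balls, and derived a sharp upper bound for general scatterers. Dinh and Vu [DV] showed that generic potentials supported in a ball attain that bound. All these results in dimension $n\ge3$ rest on the spherical symmetry of the scatterer or of a reference scatterer. For other convex obstacles, asymptotics are known in bands near the real axis [SZ3], which contain only $O(R^{n-1})$ poles. We know of no obstacle other than the ball for which the limit has been shown to exist.

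The same question arises for black holes, whose resonances are the quasinormal frequencies. A law $N(R)\sim CR^3$ was proposed in [JM]. For non-rotating black holes with positive cosmological constant, Jézéquel [J] proved $N(R)=O(R^3)$, and Hitrik and Zworski [HZ] obtained asymptotics in a small sector; see also [SaZ], [Stu]. For slowly rotating ones, Dyatlov [D] described the poles in strips.

The purpose of this work is to prove the full asymptotic formula for two families that are not spherically symmetric: all ellipsoids of revolution, and all rotating subextremal Kerr–de Sitter black holes. No smallness or genericity assumption is made.

Both problems separate into equations of the form
$$(my')'=\frac{Q}{m}\,y,\tag{1}$$
where $Q$ depends on the frequency $\lambda$, the azimuthal number $k$ and a separation constant $A$. To describe the Weyl constants, take $(\lambda,k,A)=(z,1,w)$ and set
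$$\omega=\frac{\sqrt Q}{m}\,dx,\qquad \|\gamma\|=\int_\gamma|\Re\omega|,\qquad dd^c=\frac i\pi\partial\bar\partial .$$
Homotopies of paths $\gamma$ are taken on the Riemann sphere with the poles of $\omega^2$ removed. With the angular equation we associate
$$v(z,w)=\lim_{\delta\to0+}\big(2\inf\|\gamma\|+\log 2\delta\big),\tag{2}$$
where $\gamma$ runs over the paths homotopic to the segment from $1-\delta$ to $0$. We will show that the right-hand sides of (2) and of (5) below agree almost everywhere with locally bounded plurisubharmonic functions. The letters $v$ and $u$ denote those functions, and the wedge products below are those of Bedford and Taylor [BT].

Consider first the obstacle
$$\mathcal O=\{|X'|^2/a_1^2+X_n^2/a_2^2\le1\},\qquad d:=a_2^2-a_1^2\neq0 .$$
Its angular equation is (1) with

**(O)** $\quad m=1-x^2,\quad Q=k^2-(A-d\lambda^2x^2)m$.

Set $G(\xi)=A-\lambda^2\xi^2+dk^2/(\xi^2-d)$. For $(\lambda,k,A)=(z,1,w)$ with $\Im z>0$, let
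$$\Phi(z,w)=-2ia_2z-2\int_{a_2}^\infty\Big(\sqrt{G(\xi)/(\xi^2-d)}+iz\Big)d\xi,\tag{3}$$
with the principal branch of the root. This function is holomorphic near the support of $dd^cv$.

**Theorem 1** *Let $n\ge3$ be odd. The counting function of the resonances of the exterior Dirichlet problem for $\mathcal O$ satisfies*
$$N(R)=C_{\mathcal O}R^n+o(R^n),\quad\text{as }R\to\infty,$$
*where $0<C_{\mathcal O}<\infty$ is given by*
$$C_{\mathcal O}=\frac{2}{n\,(n-3)!}\int_{\Im z>0}|z|^{-n}\,dd^c[\Re\Phi]_+\wedge dd^cv.\tag{4}$$

For $d=0$ one has $dd^cv=\int_1^\infty[w=l^2]\,dl$ and $\Re\Phi(z,l^2)=-2l\,\Re\rho(a_2z/l)$, with $\rho$ as in [S]. Then (4) reduces to the constant for the ball in [S, Lemma 4].

Next, let $\Lambda,M>0$ and $a\ne0$ be such that
$$\mu(r)=(r^2+a^2)(1-\Lambda r^2/3)-2Mr$$
has four distinct real roots. This is the subextremal range. The two largest roots $0<r_e<r_c$ are the horizons. Following Petersen and Vasy [PV], let $r_0\in(r_e,r_c)$ be the critical point of $\mu$, and set
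$$\varpi=a/(r_0^2+a^2),\qquad \mathbf T=\partial_t+\varpi\partial_\phi .$$
The multiplicity of $\lambda$ as a resonance is the dimension of the space of solutions of $\Box\varphi=0$ that are smooth across the future horizons and are annihilated by a power of $\mathbf T+i\lambda$. The resonances are discrete and have finite multiplicities [PV, Theorems 1.5 and 2.1].

With $\alpha=\Lambda a^2/3$ and $b=1+\alpha$, the angular and the radial equations are (1) with

**(K)** $\quad m=(1-x^2)(1+\alpha x^2),\quad Q=L^2-Am,\quad L=b\big(k-a(\lambda+k\varpi)(1-x^2)\big)$;

**(R)** $\quad m=\mu(r),\quad Q=A\mu-K^2,\quad K=b\big((r^2+a^2)\lambda+k\varpi(r^2-r_0^2)\big)$.

Set $\ell_j=2\pi K(r_j)/|\mu'(r_j)|$ for $j=e,c$, and $\ell=\ell_e+\ell_c$. Let $\gamma_0$ be a simple loop around $[r_e,r_c]$. For equation (R), define
$$u(z,w)=\max\Big\{\inf_{\gamma\sim\gamma_0}\|\gamma\|,\ |\Re\ell|\Big\}.\tag{5}$$

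**Theorem 2** *For every rotating subextremal Kerr–de Sitter black hole,*
$$N(R)=C_{KdS}R^3+o(R^3),\quad\text{as }R\to\infty,$$
*where $0<C_{KdS}<\infty$ is given, with $v$ related to (K), by*
$$C_{KdS}=\frac13\int_{\mathbf C^2}|z|^{-3}\,dd^cu\wedge dd^cv.\tag{6}$$

We do not estimate the remainders, and the question for general obstacles remains open.

Without spherical symmetry, the angular operator depends on $\lambda$ and is not self-adjoint. The resonances are then common zeros of two functions of $(\lambda,A)$. The growth of two entire functions does not in general control the number of their common zeros [CS]. Our main tool, Proposition 1, shows that the possible defect is a non-negative superharmonic function of the frequency. It vanishes at low frequencies, and hence everywhere.

Several ingredients are known. Plurisubharmonic functions were used to count resonances in [C], [DV]. The description of quasinormal modes by monodromy comes from the physics literature [MN], [CLMR]. The relation between traces of monodromy and curves transverse to a foliation appears, for example, in [GMN].

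## 2 Short review of the separation of variables

### The angular equations

In cases (O) and (K), equation (1) is the eigenvalue equation $\mathcal A_k(\lambda)y=Ay$ for the operator $\mathcal A_k(\lambda)=-\partial_xm\partial_x+V$ on $L^2(-1,1)$, where $V=A+Q/m$. The exponents at $x=\pm1$ are $\pm k/2$. Let $y=(1-x^2)^{|k|/2}\eta$ be the solution with $\eta$ smooth at $1$ and $\eta(1)=1$. Since the equation is even, the spectrum is the curve
$$Z_k=\{(\lambda,A);\ E_k(\lambda,A)=0\},\qquad E_k=y(0)y'(0).$$
We use throughout the scaled variables $z=h\lambda$, $w=h^2A$.

**Lemma 1** *There is $c_0>0$ such that*
$$\operatorname{dist}\big(A,[c_0k^2,\infty)\big)\le C|\lambda|(|\lambda|+|k|)\quad\text{on }Z_k.\tag{7}$$
*Moreover,*
$$\log|E_k|\le C\big(1+|\lambda|+|k|+|A|^{1/2}\big).\tag{8}$$
*If $h\le1$ and $hk$ is bounded, then in any bounded set of the $(z,w)$ space, the area of $Z_k$ and the number of its points on each line $z=\mathrm{const}$ are $O(1/h)$.*

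*Proof:* The operator $\mathcal A_k(0)$ is self-adjoint and bounded below by $c_0k^2$; in case (K) this uses $a\varpi<1$. The difference $\mathcal A_k(\lambda)-\mathcal A_k(0)$ is bounded by the right-hand side of (7), which proves (7).

We have
$$\eta(x)=1+\int_x^1\frac{ds}{m(s)(1-s^2)^{|k|}}\int_s^1(1-t^2)^{|k|}(\tilde V-A)\eta\,dt,$$
with $|\tilde V|\le C(1+|\lambda|+|k|)^2$. For $x\ge0$, the $j$-th iterate is at most $\sup|\tilde V-A|^j/(j!)^2$, which gives (8).

The same equation gives $|E_k|\ge1$ at $z=0$, $w=-C_1$, for $C_1$ large. By (7), $h\log|E_k|$ is harmonic in $z$ on a given disc of the line $w=-C_1$ if $C_1$ is large enough. By (8) and Harnack's inequality it is bounded on a smaller disc. Jensen's formula completes the proof. $\square$

### The ellipsoid

Decompose functions in spherical harmonics of degree $l$ in $X'$, and multiply by $|X'|^{(n-3)/2}$. This turns the problem into the one for $n=3$ with azimuthal number $k=l+(n-3)/2$. That problem occurs with multiplicity $2l^{n-3}(1+o(1))/(n-3)!$.

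Let therefore $n=3$. Let $S_k(\lambda)$ be the scattering matrix on the $k$-th Fourier mode, and let $s_k=\det S_k$. The resonances of this mode are the negatives of the zeros of $s_k$ in $\Im\lambda>0$, with multiplicities [DZ].

Use the coordinates
$$X_3=\xi x,\qquad |X'|^2=(\xi^2-d)(1-x^2),\qquad \xi\ge\xi_*:=\sqrt{\max(d,0)} .$$
The boundary is $\xi=a_2$, and the radial equation is
$$((\xi^2-d)y')'=Gy.\tag{9}$$
Let $f\sim e^{i\lambda\xi}/\xi$ be its outgoing solution. Let $Y$ be the solution that extends a given angular eigenfunction to a smooth solution of the Helmholtz equation in $\mathbf R^3$. Thus $Y$ is the regular solution at $\xi_*$ if $d>0$, and $Y$ has the parity of the eigenfunction if $d<0$. We write $[y,\tilde y]=m(y\tilde y'-y'\tilde y)$ for Wronskians; here $m=\xi^2-d$.

Pairing the angular equation with $\bar y$ gives $A=A_1+d\lambda^2\beta$ on $Z_k$, with $A_1\ge k^2$ and $0\le\beta\le1$. Therefore
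$$G=(A_1+dk^2/m)-\lambda^2(\xi^2-d\beta).\tag{10}$$
For $\Im\lambda>0$ and $\xi>\xi_*$, this is a non-zero element of the convex cone $\Gamma$ generated by $1$ and $-\lambda^2$. Integrating (9) by parts, we see that $Y$ and $f$ do not vanish, and that $Y'/Y$ and $-f'/f$ belong to $\Gamma\setminus0$. Hence
$$U=1-\frac{2i\epsilon\lambda\,Y(a_2)}{[f,Y]\,f(a_2)}\tag{11}$$
is holomorphic near $Z_k$ for $\Im\lambda>0$. Here $\epsilon=\pm1$ is the parity of the eigenfunction under the antipodal map.

**Lemma 2** *For $\Im\lambda>0$, $s_k(\lambda)$ is the product of $U(\lambda,A)$ over the eigenvalues $A$ of $\mathcal A_k(\lambda)$.*

*Proof:* For real $\lambda\neq0$, $Y$ is a multiple of $\bar f-\epsilon f$. So the angular eigenfunction is an eigenfunction of $S_k$ with eigenvalue $\epsilon\bar f(a_2)/f(a_2)$, which equals (11). These eigenfunctions form an orthonormal basis, so the formula holds for real $\lambda$.

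On any disc in $\lambda$, all but finitely many eigenvalues $A_j$ are simple and holomorphic, with uniformly bounded spectral projections $P_j$. The numbers $U(\lambda,A_j)-1=\operatorname{tr}P_j(S_k-I)$ decay rapidly in $j$, because $S_k-I$ is smoothing. The formula therefore extends by analytic continuation. $\square$

### The black hole

In Boyer–Lindquist coordinates, with $x=\cos\theta$ and $m$ as in (K),
$$(r^2+a^2x^2)\Box=\partial_r\mu\partial_r-\frac{b^2}{\mu}\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2-\mathcal A,$$
$$\mathcal A=-\partial_xm\partial_x-\frac{b^2}m\big(a(1-x^2)\partial_t+\partial_\phi\big)^2 .$$
On modes $e^{-i(\lambda+k\varpi)t+ik\phi}$ this gives (K) and (R).

Put $\beta_j=i\ell_j/\pi$, and let $y_j^\pm=|r-r_j|^{\mp\beta_j/2}(1+\dots)$ be the Frobenius solutions of (R). In the coordinates $t_*,\phi_*$ of [PV], a mode is smooth across $r=r_j$ if and only if $|r-r_j|^{\beta_j/2}y$ extends smoothly. The function
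$$W(\lambda,k,A)=\frac{[y_e^+,y_c^+]}{\Gamma(1-\beta_e)\Gamma(1-\beta_c)}$$
is entire.

**Lemma 3** *The multiplicity of $\lambda_0$ is the sum, over $k$ and $A_0$, of the intersection multiplicities of $W=0$ and $E_k=0$ at $(\lambda_0,A_0)$.*

*Proof:* The commuting operators $\partial_\phi$ and $\mathcal A$ split the finite-dimensional space of generalized modes into joint generalized eigenspaces. Fix $k$ and $A_0$. Let $\mathcal R$ be the ring of holomorphic germs at $(\lambda_0,A_0)$, and let $\mathcal R'$ be the module of functionals $F\mapsto P(\partial)F(\lambda_0,A_0)$, with $P$ a polynomial.

Assign to a mode $\varphi$ the functional $F\mapsto F(i\mathbf T,\mathcal A)\varphi|_{t_*=0}$. This identifies the joint eigenspace with the space of smooth $\mathcal R'$-valued solutions of the two separated equations. The inverse map applies the functional to $e^{-i\lambda t_*}$. The angular equation restricts the values to the annihilator of $E_k$, which is the dual of $\mathcal R/(E_k)$.

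At a horizon, smooth solutions are convergent power series $\sum c_i(r-r_j)^i$, and $i(i-\beta_j)c_i$ is a linear combination of the preceding coefficients. If $\beta_j(\lambda_0)$ is not a positive integer, the solutions are parametrized by $c_0$. If it equals $i_0\ge1$, they are parametrized by $(c_0,c_{i_0})$, subject to one relation $(i_0-\beta_j)c_{i_0}=Pc_0$. In that case $y_j^+/\Gamma(1-\beta_j)$ corresponds, up to a unit, to the cofactor vector $(i_0-\beta_j,P)$.

Matching at an interior point thus gives a square linear system over $\mathcal R$ whose determinant is a unit times $W$. Our dimension is that of the cokernel of its transpose over $\mathcal R/(E_k)$. This ring is free of finite rank over $\mathbf C\{\lambda-\lambda_0\}$. So the dimension is the order of vanishing of the determinant taken over $\mathbf C\{\lambda-\lambda_0\}$. That determinant is the same as for multiplication by $W$, and its order is $\dim\mathcal R/(E_k,W)$. $\square$

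Let $\mathbf M$ be the monodromy of (R) along $\gamma_0$. It is the product of two local monodromies, with eigenvectors $y_j^\pm$ and eigenvalues $e^{\pm\ell_j}$. Therefore
$$\operatorname{tr}\mathbf M=2\cosh\ell-4\tau\sinh\ell_e\sinh\ell_c,\qquad \tau=\frac{[y_e^+,y_c^+][y_e^-,y_c^-]}{[y_e^+,y_e^-][y_c^+,y_c^-]} .$$
Since $[y_j^+,y_j^-]=\beta_j\mu'(r_j)$, the reflection formula for the Gamma function gives
$$U:=\operatorname{tr}\mathbf M-2\cosh\ell=-\frac{4\pi^2}{|\mu'(r_e)\mu'(r_c)|}\,W(\lambda,k,A)\,W(-\lambda,-k,A).\tag{12}$$
We use the letter $U$ for both problems, since (11) and (12) play the same role. By Gronwall's inequality on $\gamma_0$, the function (12) satisfies the bound (8).

For real $\lambda,A$ we have $y_j^-=\overline{y_j^+}$, and the Plücker identity gives $\tau\ge1$ when $\ell_e\ell_c>0$. Hence
$$|U|\ge1\quad\text{on }Z_k,\quad\text{for real }\lambda\ge C(1+|k|).\tag{13}$$

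Let $n_k(R)$ be the number of zeros of $U$ on $Z_k$ with $|\lambda|\le R$. Since $E_{-k}(-\lambda,A)=E_k(\lambda,A)$, Lemma 3 and (12) give
$$N(R)=\tfrac12n_0(R)+\sum_{k\ge1}n_k(R).\tag{14}$$

## 3 Preliminary results

Let $\Omega\subset\mathbf C$ be a domain, let $\mathrm{pr}(z,w)=z$, and let $h\to0$ along a sequence. Let $Z^h$ be divisors in $\Omega\times\mathbf C$ whose area and fibres are locally $O(1/h)$, as in Lemma 1. Let $U_h$ be holomorphic near $Z^h$. Set
$$\sigma_h=h[Z^h],\qquad u_h=h\log|U_h|,\qquad \nu_h=dd^c(u_h\sigma_h).$$
Thus $\nu_h$ is $h^2$ times the counting measure of the zeros of $U_h$ on $Z^h$. We assume:

(i) $u_h$ is locally bounded above on $Z^h$, uniformly in $h$.

(ii) Over each compact subset of $\Omega$ there is $\rho$ such that $|U_h|\ge1/2$ on $Z^h\cap\{|w|\ge\rho\}$ for small $h$.

**Lemma 4** *Suppose also that $u_h\ge-C$ on the part of $Z^h$ over some segment $I\subset\Omega$. Then $\nu_h$ and $u_h\sigma_h$ have locally bounded mass.*

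*Proof:* We work over a relatively compact subdomain containing $I$. A component of $Z^h$ on which $U_h$ vanished would be proper over it by (ii), and so would pass over $I$. Hence there is no such component.

Let $\chi(w)\ge0$ be a cut-off function equal to $1$ for $|w|\le2\rho$, and set $\Psi_h=\mathrm{pr}_*(\chi u_h\sigma_h)$. Then
$$dd^c\Psi_h=\mathrm{pr}_*\nu_h+\vartheta_h,$$
where $\vartheta_h$ collects the terms containing derivatives of $\chi$. Near $\operatorname{supp}d\chi$, the function $u_h$ is bounded and harmonic on $Z^h$. So $du_h\wedge d^cu_h\wedge\sigma_h=\frac12dd^c(u_h^2\sigma_h)$ has bounded mass there, and hence so does $\vartheta_h$.

Add to $\Psi_h$ the logarithmic potential of $|\vartheta_h|$. The sum is subharmonic and bounded above, and its integral over $I$ is bounded below. It is therefore bounded in $L^1_{\rm loc}$. This bounds $\nu_h$ and $|u_h|\sigma_h\wedge dd^c|z|^2$.

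For the remaining component, subtract a constant so that $u_h\le0$. Test $\nu_h\ge0$ against $\psi=\zeta(z)^2\chi(w)|w|^2$, where $\zeta$ is a cut-off function. For $|w|\le2\rho$ we have
$$dd^c\psi\ge\tfrac12\zeta^2dd^c|w|^2-C\,dd^c|z|^2,$$
and $u_h$ is bounded on the rest of the support. This bounds $\zeta^2|u_h|\sigma_h\wedge dd^c|w|^2$. $\square$

Call a closed set *thin* if, outside a complex curve, it is locally contained in a finite union of sets
$$\{\Re f=\Re g=0\},\qquad f,g\text{ holomorphic},\quad df\wedge dg\not\equiv0 .$$
Let $Z^0$ be the set of limit points of the curves $Z^h$.

**Proposition 1** *Assume (i), (ii), and that $\sigma_h\to\sigma=dd^cv$ with $v$ plurisubharmonic and locally bounded. Let $u$ be plurisubharmonic and locally bounded near $Z^0$. Let $\Sigma\subset Z^0$ be a thin set such that $\mathrm{pr}:\Sigma\to\Omega$ is proper and not onto. Suppose that whenever $Z^h\ni p_h\to p$,*
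$$\limsup u_h(p_h)\le u(p).$$
*If $p\notin\Sigma$, suppose also that $u$ is continuous near $p$ and that $u_h(p_h)\to u(p)$. Then*
$$\nu_h\to dd^cu\wedge dd^cv .$$

*Proof:* Lemma 4 applies with $I$ disjoint from $\mathrm{pr}\,\Sigma$. Pass to a subsequence along which $u_h\sigma_h\to\Theta$, and set $\nu=dd^c\Theta\ge0$. Approximating $u$ from above by continuous functions, we see that
$$T:=u\sigma-\Theta\ge0 .$$
Moreover, $\operatorname{supp}T\subset\Sigma$, and $dd^cT=dd^cu\wedge dd^cv-\nu$ is a measure.

We claim that $T$ has no mass on $\{\Re f=\Re g=0\}$ at points where $df\wedge dg\neq0$. This is a support theorem of a familiar kind, cf. [Ba]. The functions
$$\psi_\varepsilon=\sqrt{(\Re f)^2+\varepsilon^2}+\sqrt{(\Re g)^2+\varepsilon^2}$$
are plurisubharmonic and bounded in $C^1$. Since $dd^cT$ is a measure, integration by parts shows that $T\wedge dd^c\psi_\varepsilon$ has locally bounded mass. On the set in question, $dd^c\psi_\varepsilon\ge c\varepsilon^{-1}dd^c(|z|^2+|w|^2)$. Letting $\varepsilon\to0$ proves the claim.

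Outside a complex curve, $T$ is therefore locally carried by finitely many curves $\{df\wedge dg=0\}$. These are closed sets, so they contain its support. Thus $\operatorname{supp}T$ lies in a countable union of complex curves.

The measure $dd^cu\wedge dd^cv$ gives no mass to pluripolar sets [BT]. Since $dd^cT$ is carried by $\operatorname{supp}T$, it follows that $dd^cT\le0$.

Now $\mathrm{pr}_*T$ is a non-negative superharmonic function on $\Omega$. It vanishes on the open set $\Omega\setminus\mathrm{pr}\,\Sigma$, so it vanishes identically. Then $\mathrm{pr}_*dd^cT=0$. As $dd^cT$ has a sign, $dd^cT=0$. $\square$

We will sum over $k$ as follows. Let $n_k$ be increasing functions such that, for $R\ge1$,
$$n_k(R)\le CR^2,\qquad n_k(R)=0\ \text{ for }k>CR.\tag{15}$$
Suppose that $k^{-2}n_k(kt)\to\nu(|z|\le t)$ for almost every $t$. Then dominated convergence gives, for $j\geq 0$,
$$R^{-j-3}\sum_{k\ge1}k^jn_k(R)\to\int_0^\infty s^{j+2}\,\nu(|z|\le1/s)\,ds=\frac1{j+3}\int|z|^{-j-3}d\nu<\infty.\tag{16}$$

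## 4 Preliminaries about the complex WKB method

In all cases $Q(\lambda,k,A)=h^{-2}Q(h\lambda,hk,h^2A)$. From now on, $Q$, $q=\sqrt Q$ and $\omega$ are evaluated at the scaled parameters. Unless stated otherwise, $h=1/k$.

Let $\mathcal X$ be the Riemann sphere without the poles of $\omega^2$. In case (O), infinity is a pole of order four. In cases (K) and (R), infinity belongs to $\mathcal X$, and (1) has exponents $0$ and $3$ there. No logarithm occurs, because $m$ and $Q$ have no cubic terms. So continuation of solutions depends only on the homotopy class of a path in $\mathcal X$.

The functions $\psi_\pm=q^{1/2}y\pm q^{-1/2}hmy'$ satisfy
$$\psi_\pm'=\pm\frac{q}{hm}\psi_\pm+\frac{q'}{2q}\psi_\mp .\tag{17}$$
Call a piecewise $C^1$ path avoiding the zeros of $Q$ *progressive* if $\Re\omega(\dot\gamma)>0$ for a continuous branch of $\omega$. For a loop we require the branch to close up. Volterra iteration shows that the propagator of (17) along a compact progressive path is
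$$e^{h^{-1}\int_\gamma\omega}\big(\operatorname{diag}(1,0)+O(h)\big).\tag{18}$$
The same path stays progressive for nearby parameters, and (18) is uniform in them.

Along any path avoiding the zeros, the propagator is $O(e^{\|\gamma\|/h})$. Comparing with (18), we see that progressive paths and loops minimize $\|\gamma\|$ in their homotopy classes.

Call $(z,w)$ *regular* if $Q$ has four simple zeros on the Riemann sphere, all in $\mathcal X$. The other parameters form an algebraic curve $\mathcal D$. For regular parameters, $|\omega|$ is a complete flat metric on $\mathcal X$ with four cone points of angle $3\pi$.

We recall some facts from [St]. Every path is homotopic to a geodesic, and geodesics lift to embedded arcs in the universal cover. A geodesic is a chain of straight segments, meeting at zeros of $Q$ with angles at least $\pi$ on both sides. The class of $\gamma_0$ contains a closed geodesic, which may be taken to pass through a zero. A segment is *vertical* if $\Re\omega=0$ on it.

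By an *elliptic period* we mean a germ $\oint_c\omega$, where $c$ is a cycle on the elliptic curve $q^2=Q$ that avoids the poles and is not homologous to zero on the compact curve. Its $w$-derivative is $\pm\frac12\oint_cdx/q$, which is not zero.

**Lemma 5** *Let the parameters be regular.*

*(a) A geodesic without vertical segments becomes progressive after a small deformation near the zeros.*

*(b) In case (R), the integral of $\omega$ over a progressive loop homotopic to $\gamma_0$ is an elliptic period.*

*(c) The integral over a vertical segment joining two zeros is an elliptic period or half of one, unless the segment is a loop cutting off a single double pole of $\omega^2$. In that case it is $\pm2\pi i$ times the residue of $\omega$.*

*(d) Locally in the parameters, the integrals over segments of bounded length joining zeros belong to a finite set of germs, and the lengths of these segments are bounded below.*

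*Proof:* (a) Three vertical rays leave each zero and divide a neighbourhood of it into three sectors of angle $\pi$. By the angle condition, the incoming and the outgoing segments lie in different sectors. Any two sectors are adjacent. Push the path off the zero, across their common ray.

(b) A simple loop that is progressive or vertical has total turning zero. By the Gauss–Bonnet formula, on each side of it the poles of $\omega^2$ have total order two more than the number of zeros. So either the loop cuts off a single double pole, or it has two zeros on each side. In the second case it lifts to a non-trivial cycle. This proves (b) for simple loops.

A non-simple progressive loop in general position that is homotopic to a simple one bounds an embedded monogon or bigon [HS]. By Gauss–Bonnet, no disc in $\mathcal X$ is bounded by a progressive arc with one corner. So we have a bigon, and at each of its corners both sides leave to the same side of the vertical. Exchanging the two sides removes double points. It preserves the homotopy class, the progressive property and the integral. We conclude by induction.

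(c) A vertical segment with distinct ends is embedded, and its preimage is a non-trivial cycle. A vertical loop is approximated by closed vertical curves, on the side that does not contain the third ray. The count in (b) applies to these curves.

(d) After an isotopy that fixes the positions of the zeros, nearby metrics are uniformly equivalent on compact sets. A ball in the universal cover contains finitely many zeros. $\square$

## 5 Asymptotics of the angular determinant

Let $Z^h$ be the scaled curve $Z_k$, with $h=1/k$, and let $Z^0$ be its limit set. Write
$$Q=Q(1)+(1-x^2)(q_0+q_1x^2).$$
Here $Q(1)>0$ is constant, and $q_0,q_1$ are polynomials in $(z,w)$ with $dq_0\wedge dq_1\not\equiv0$.

**Proposition 2** *In cases (O) and (K), $h\log|E_k|$ converges in $L^1_{\rm loc}(\mathbf C^2)$ to a locally bounded plurisubharmonic function $v$, given almost everywhere by (2). Outside $\mathcal D$ and the thin set $\{\Im q_0=\Im q_1=0\}$, the set $Z^0$ is locally contained in a finite union of hypersurfaces $\{\Re g=0\}$, where $g$ is an elliptic period.*

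*Proof:* Near $x=1$, choose the branch of $\omega$ with residue $1/2$, and its primitive $F=\frac12\log(1-x^2)+o(1)$. A punctured neighbourhood of $1$ is a half-infinite flat cylinder whose circles are vertical. Fix a real $x_0<1$ in it, so close to $1$ that the segment from $1$ to $x_0$ is progressive. This can be done locally uniformly in $(z,w)$.

The coefficient $q'/q$ is bounded on that segment. Volterra iteration from $x=1$ gives, for the regular solution,
$$\psi_+(x_0)=c\,e^{F(x_0)/h}(1+O(h)),\qquad \psi_-(x_0)=O(h)\psi_+(x_0),$$
with a constant $c\ne0$.

Call $(z,w)$ *good* if this segment can be continued to a progressive path $\gamma$ from $x_0$ to $0$, homotopic to the real segment. The good set is open. By (18), locally uniformly on it,
$$h\log|E_k|\to2\Re F(x_0)+2\|\gamma\|.\tag{19}$$
In particular it does not meet $Z^0$. The limit (19) is (2), and it is at least $2\Re F(x_0)$. In view of (8), the proposition will follow once we show that the points that are not good lie in the stated union of hypersurfaces.

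Let $(z,w)$ be regular, with $(\Im q_0,\Im q_1)\neq0$. If $\Im(q_0+q_1x^2)$ has no zero in $[0,1)$, then the real segment is progressive and the point is good.

Otherwise, the only root $x^2$ of this expression lies in $[0,1)$. Then $\omega^2$ is not real along the part $|x|>1$ of the real axis. In case (K) it is also not real along the part $|x|>\alpha^{-1/2}$ of the imaginary axis, and both arcs continue through infinity. Call all these arcs *barriers*. They join poles to poles, they are nowhere vertical, and they miss $[0,x_0]$. Every double pole is an end of a barrier.

Let $\gamma$ be the geodesic from $x_0$ to $0$. We claim that no vertical segment of $\gamma$ crosses a barrier. Suppose that one does, and lift to the universal cover. The lifted barrier separates the cover, and both ends of $\gamma$ lie on the same side of it. So $\gamma$ meets it again, and the two arcs bound a disc.

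By Gauss–Bonnet, the barrier turns towards this disc by at least the sum of the two corner angles. Its direction must then become parallel to that of the vertical segment at some point. This is a contradiction, and the claim follows. In particular, $\gamma$ contains no vertical loop around a single pole.

The first segment of $\gamma$ leaves the cylinder, so $\Re F$ increases strictly along it. If no other segment is vertical, the point is good by Lemma 5(a). If an interior segment is vertical, Lemma 5(c) gives $\Re g=0$ for an elliptic period $g$. If the last segment is vertical, the same holds for its union with its image under $x\mapsto-x$, which joins two distinct zeros.

The length of $\gamma$ is locally bounded. By Lemma 5(d), only finitely many $g$ occur locally. $\square$

## 6 Proof of Theorem 1

We apply Proposition 1 with $\Omega=\{\Im z>0\}$, the function $U$ from (11), and $u=[\Re\Phi]_+$.

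### Asymptotics of $U$

By (10), the points of $Z^h$ and $Z^0$ have the form $w=w_1+dz^2\beta$, with $w_1\ge1$ and $0\le\beta\le1$. Let $z$ stay in a compact subset of $\Omega$, and fix $\xi_1\in(\xi_*,a_2)$. For $\xi\ge\xi_1$ and $q=\sqrt{mG}$, we have, uniformly in $w_1$,
$$\Re(q/m)\ge c,\qquad |q'/q|\le C/\xi .$$
Volterra iteration in (17), starting from infinity, gives at $\xi=a_2$
$$f=(-iz/q)^{1/2}e^{-\Phi/2h}(1+O(h)),\qquad hmf'/f=-q(1+O(h)).$$

At $\xi_1$, both $q$ and $hmY'/Y$ lie in the cone $\Gamma$, whose angle is less than $\pi$. So $\psi_-/\psi_+$ is bounded there for the solution $Y$. By (18), $hmY'/Y=q(1+O(h))$ at $a_2$. Substituting in (11), we get
$$U=1+\epsilon\,e^{\Phi/h}(1+O(h))\quad\text{on }Z^h.\tag{20}$$

By (10), $\Re(q/m)$ is bounded below both by $c\sqrt{w_1}/\xi$ and by $\Im z-C|z|\xi^{-2}$. Using the first bound on $[a_2,2a_2]$ and the second beyond, we obtain
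$$\Re\Phi\le C|z|-c\sqrt{w_1},\tag{21}$$
locally uniformly in $\arg z\in(0,\pi)$.

Set $\Sigma=Z^0\cap\{\Re\Phi=0\}$. By (20), (21) and Proposition 2, all hypotheses of Proposition 1 hold, except possibly the thinness of $\Sigma$. That follows from the next lemma.

**Lemma 6** *If $g$ is an elliptic period of (O), then $d\Phi\wedge dg\not\equiv0$.*

*Proof:* Suppose that $d\Phi\wedge dg\equiv0$. Continue this identity analytically to a generic point of the curve
$$\mathcal C=\{G(a_2)=0\}=\{w=w_0+a_2^2z^2\},\qquad w_0=-d/a_1^2\notin\{0,1\}.$$
There a simple turning point meets the end $a_2$ of the path of integration. With $\tau=G(a_2)$, we have $\Phi=\Phi_0+\tau^{3/2}\Phi_1$, where $\Phi_0,\Phi_1,g$ are holomorphic and $\Phi_1\neq0$. The coefficient of $\tau^{1/2}$ in the identity shows that $g$ is constant along $\mathcal C$.

Now follow $\mathcal C$ to $z=0$. Two zeros of $Q$ stay bounded, and two tend to infinity like $1/z$. Between them, $\omega\sim\sqrt w\,dx/x$. Let $c_1$ be the lift of a fixed large circle. If the cycle of $g$ has non-zero intersection number with $c_1$, then $|g|$ grows like $|\log z|$, which is impossible.

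The residues of $\omega$ are constant. Therefore $g$ is a constant plus a non-zero multiple of $\oint_{c_1}\omega$. Expanding in $z$, we find
$$\Big(\frac1{2\pi i}\oint_{c_1}\omega\Big)^2=w-\frac{dz^2}2\Big(1-\frac1w\Big)+O(z^4).$$
On $\mathcal C$ this equals $w_0+\frac12a_2^2z^2+O(z^4)$, which is not constant. $\square$

Hence $\nu_h\to\nu:=dd^cu\wedge dd^cv$ over $\Omega$. By Lemma 2, $\mathrm{pr}_*\nu_h$ is $k^{-2}$ times the counting measure of the zeros of $s_k(kz)$.

### Summation over $k$

The cut-off resolvent of a convex obstacle is polynomially bounded in $\Im\lambda\ge0$, see [DZ]. The representation [S, (21)] of the scattering matrix and the expansion [S, (30)] then give two estimates in that half-plane. First, $\|S(\lambda)-I\|\le Ce^{C|\lambda|}$. Second, $S(\lambda)-I$ has norm at most $e^{-l}$ on the spherical harmonics of degree at least $l$, provided that $l\ge C(1+|\lambda|)$.

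The $k$-th mode contains one harmonic of each degree $l\ge k$. Therefore
$$\log|s_k(\lambda)|\le C(1+|\lambda|)^2,\qquad s_k(\lambda)\neq0\ \text{ for }k\ge C(1+|\lambda|).$$
Also $|s_k|=1$ on the real line. Since $S(0)=I$, there is $\delta>0$ with $|s_k(i\delta)|\ge1/2$ for all $k$.

Let $n_k^\varepsilon(R)$ count the zeros of $s_k$ with $|\lambda|\le R$ and $\varepsilon<\arg\lambda<\pi-\varepsilon$. Apply the Poisson–Jensen formula at $i\delta$ in the half-disc of radius $2R$. The semicircle has harmonic measure $O(1/R)$, and the Green function is at least $c_\varepsilon/R$ at the zeros counted. So $n_k^\varepsilon$ satisfies (15).

We can now use (16) with $j=n-3$. For all but countably many $\varepsilon$, the number of resonances in the corresponding sector is asymptotic to $R^n$ times the right-hand side of (4), with the integral restricted to that sector.

For a strictly convex obstacle, the remaining resonances number at most $C\varepsilon^{3/2}R^n$ for large $R$ [SZ2]. Letting $\varepsilon\to0$ gives the asymptotic formula. The constant is finite by [M].

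### Positivity

The functions $\mathrm{pr}_*(u\sigma_h)$ are subharmonic and converge weakly to $\Psi=\mathrm{pr}_*(u\,dd^cv)$. We have $dd^c\Psi=\mathrm{pr}_*\nu$. By (21), $\Psi$ vanishes on an open set. If $\nu=0$, then $\Psi$ is harmonic, so $\Psi\equiv0$. The sub-mean value inequality then gives $\mathrm{pr}_*(u\sigma_h)(it)\to0$ for every $t>0$.

For $z=it$ the angular operator is self-adjoint. By the usual Weyl law, it has at least $c/h$ scaled eigenvalues within distance $1$ of
$$\min_x\big((1-x^2)^{-1}-dt^2x^2\big)=-\max(d,0)\,t^2+O(t).$$
At those points, (3) gives $\Phi/t\to2\max(a_1,a_2)$ as $t\to\infty$. So $u\ge1$ there for large $t$, a contradiction. Hence $C_{\mathcal O}>0$. $\square$

## 7 Proof of Theorem 2

In this section $U$ is given by (12), and $Q$, $\omega$ refer to (R) unless stated otherwise. Call a scaled parameter *good* if there is a progressive loop homotopic to $\gamma_0$ whose period $g=\oint\omega$ satisfies $\Re g\ne|\Re\ell|$. This is an open condition. By (12) and (18), locally uniformly on the good set,
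$$h\log|U|\to\max(\Re g,|\Re\ell|)>0.\tag{22}$$

### Low frequencies

**Lemma 7** *Let the parameters $(\lambda,k,A)$ be real, with $A>0$, and let $Q>0$ somewhere in $(r_e,r_c)$. Then the set where $Q>0$ in $(r_e,r_c)$ is an interval $(t_1,t_2)$. The parameters are good, and*
$$g=|\ell_e|+|\ell_c|+2B,\qquad B=\int_{t_1}^{t_2}\frac{\sqrt Q}{\mu}\,dr>0 .$$

*Proof:* The quartic $Q$ has no cubic term, so it has at most three positive roots. It is negative just outside $[r_e,r_c]$. Hence it has exactly two roots $t_1<t_2$ in $[r_e,r_c]$, and they are simple.

Let $F$ be a primitive of $\omega$ in the upper half-plane, with $\Re F$ increasing on $(t_1,t_2)$. Suppose first that $t_1>r_e$. Then $\Re F$ is constant on $(r_e,t_1)$. Since $F-F(t_1)\sim c(r-t_1)^{3/2}$, it is smaller than that constant just above this interval. Along a small clockwise semicircle around $r_e$, it increases by $|\ell_e|/2$.

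Start on the real axis to the left of $r_e$, and follow the semicircle almost to its end. Then move along $(r_e,t_1)$, slowly approaching the level $\Re F(t_1)$, and pass above $t_1$ into $(t_1,t_2)$. This can be done with $\Re F$ strictly increasing.

If $t_1=r_e$, then $\ell_e=0$ and $F-F(r_e)\sim c(r-r_e)^{1/2}$, so we simply pass above $r_e$. The right end is treated in the same way. The resulting arc and its complex conjugate form a progressive loop with the stated period. $\square$

At $\lambda=0$ we have $K(r_0)=0$, so $Q(r_0)>0$ whenever $A>0$. Hence the compact set
$$\{\lambda=0,\ A\ge c_0k^2,\ |k|+A^{1/2}=1\}$$
has a complex neighbourhood consisting of good parameters. Take $1/h=|k|+|A|^{1/2}$, and use (7) and (22). We get $\varepsilon>0$ such that, on $Z_k$,
$$|k|+|A|^{1/2}\ge\varepsilon^{-1}\max(1,|\lambda|)\quad\Longrightarrow\quad|U|\ge1.\tag{23}$$

This gives the second condition in (15), and hypothesis (ii) of section 3. For the first condition in (15), take any sequence with $h=1/R\to0$ and $|k|\le CR$. By (13), Lemma 4 applies with $\Omega=\mathbf C$ and $I$ a real segment far to the right. So $n_k(R)/R^2$ is bounded along every such sequence, and (15) holds.

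### The radial limit

From now on $h=1/k$. Let $(z,w)$ be regular, and consider the closed geodesic homotopic to $\gamma_0$. Its length is locally bounded. If it has no vertical segment, Lemma 5(a) gives a progressive loop. The period $g$ of that loop is a sum of integrals over boundedly many segments. Note that $\ell$ is a sum of two numbers of the form $\pm2\pi i\operatorname{Res}\omega$.

By Lemma 5, the regular points that are not good are therefore locally contained in a finite union of hypersurfaces $\{\Re f=0\}$. Each $f$ is of one of two kinds:

- an elliptic period, which includes the case $f=g\pm\ell$;
- a function $2\pi K(r_j)/\mu'(r_j)$, where $r_j$ is a root of $\mu$. This is a non-constant function of $z$ alone.

So the good set has full measure. By (22) and the upper bound on $U$, the functions $h\log|U|$ converge in $L^1_{\rm loc}$ to a plurisubharmonic function $u\ge0$, given almost everywhere by (5). Hartogs' lemma gives the $\limsup$ condition of Proposition 1.

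Let $\Sigma$ be the set of points of $Z^0$ that are not good. By the argument leading to (23), $\Sigma$ is proper over $\mathbf C$ and has no points over $z=0$. It remains to show that $\Sigma$ is thin.

### A point at the top of the barrier

Let $A_*(\lambda,k)=\min_{(r_e,r_c)}K^2/\mu$, and consider first $(\lambda,k,A)=(1,0,A_*)$.

There $Q\le0$ on $[r_e,r_c]$. Since $Q$ has at most three positive roots, it has exactly one root $r_*$ in this interval, and that root is double. The other two roots are simple. Indeed, otherwise both would equal $-r_*$ and $Q$ would be even, whereas its linear coefficient is $-2MA_*\ne0$.

Since $\mu<r^2+a^2$ for $r>0$, we have $A_*>a^2b^2$. The angular polynomial at this point is
$$(1-x^2)\big(a^2b^2(1-x^2)-A_*(1+\alpha x^2)\big).$$
It has simple zeros at $\pm1$, and two simple imaginary zeros different from $\pm i\alpha^{-1/2}$. For small $k>0$, the first two become $\pm t$ with $t<1$.

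Let $\mathcal I=\int_{-t}^t\sqrt{-Q}\,dx/m$ be the action of (K). The sum $\mathcal I+\pi k$ is an integral over a fixed contour around $[-1,1]$, so $\mathcal I$ is analytic up to $k=0$. At $k=0$, homogeneity shows that $\mathcal I(\lambda,0,A_*(\lambda,0))$ is a positive multiple of $\lambda$.

Fix a small $k>0$ and rescale to $k=1$. We obtain a real point $p_*$ with the following properties.

1. The point $p_*$ is regular for (K). The polynomial $Q$ of (R) has one double and two simple zeros, none at a pole, and $\ell_e,\ell_c>0$.
2. The function $B$ of Lemma 7 extends holomorphically near $p_*$, as $w-A_*(z,1)$ times a factor that is positive at real points.
3. $d\mathcal I\wedge dB\neq0$ at $p_*$.

**Lemma 8** *If $f$ is an elliptic period of (R) and $g$ is an elliptic period of (K), then $df\wedge dg\not\equiv0$.*

*Proof:* Suppose that $df\wedge dg\equiv0$. The identity persists under continuation in the complement of the two discriminant curves. Let $c$ be the cycle of $f$, and let $\delta$ be the cycle that vanishes at $p_*$.

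We first arrange that the intersection number $\langle c,\delta\rangle$ is not zero. If no continuation achieved this, the monodromy would preserve $\pm\delta$. Let $\tau$ be the modulus of the radial elliptic curve, in a homology basis starting with $\delta$. Then $e^{2\pi i\tau}$ would be a bounded single-valued holomorphic function on the complement of an algebraic curve, hence a constant. But it never vanishes, and it tends to $0$ at $p_*$.

Now go once around the radial discriminant near $p_*$. The germ $g$ does not change. By the Picard–Lefschetz formula, $f$ changes by $\pm\langle c,\delta\rangle f_\delta$, where $f_\delta=\oint_\delta\omega$. Thus $df_\delta\wedge dg\equiv0$. Since $dg\ne0$, we get
$$df\wedge df_\delta\equiv0 .$$

Continue this identity to large $w=s^2$, where the zeros of $Q$ approach the roots of $\mu$. Up to small loops around the poles, the two cycles become cycles $c_1,c_2$ on the curve $y^2=\mu$, with $\langle c_1,c_2\rangle\ne0$. The two periods have the expansions
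$$s\oint_{c_i}\frac{dr}{\sqrt\mu}+\rho_i(z)-\frac1{2s}\oint_{c_i}\frac{K^2\,dr}{\mu^{3/2}}+O(s^{-3}),\qquad i=1,2,$$
where the $\rho_i$ are sums of residues.

In their Jacobian with respect to $(z,s)$, take the coefficient of $z/s$. Its vanishing says that
$$\oint_{c_1}\frac{dr}{\sqrt\mu}\oint_{c_2}\eta-\oint_{c_2}\frac{dr}{\sqrt\mu}\oint_{c_1}\eta=0,\qquad \eta=\frac{(r^2+a^2)^2\,dr}{\mu^{3/2}} .$$
The differential $\eta$ has double poles without residues at the four branch points. By Riemann's bilinear relation, the left-hand side equals
$$\pm2\pi i\,\langle c_1,c_2\rangle\sum_{\mu(r_j)=0}\frac{4(r_j^2+a^2)^2}{\mu'(r_j)^2}.$$
All four roots are real, so this is not zero. $\square$

If $f$ is a non-constant function of $z$ alone, then $df\wedge dg\neq0$ because $\partial_wg\neq0$. Together with Lemma 8 and Proposition 2, this shows that $\Sigma$ is thin.

Proposition 1 now gives $\nu_h\to\nu:=dd^cu\wedge dd^cv$. The asymptotic formula with the finite constant (6) follows from (14), (15) and (16).

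### Positivity

At $p_*$, the angular geodesic from $x_0$ to $0$ consists of two real segments. They meet at $t$ with angles $3\pi/2$ on both sides. This configuration persists for nearby complex parameters, and the integral over the second segment is $\pm i\mathcal I/2$. By (19), near $p_*$ the function $v$ is the sum of $|\Im\mathcal I|$ and a pluriharmonic function. Hence
$$dd^cv=\frac1\pi\int_{\mathbf R}[\mathcal I=s]\,ds .$$

Use $(\mathcal I,B)$ as holomorphic coordinates near $p_*$. If $\nu=0$, then $u-\Re\ell$ is harmonic on almost every disc $\{\mathcal I=s\}$. By Lemma 7 and (22), it equals $2\Re B$ near the points of that disc where $B$ is real and positive. It then equals $2\Re B$ on the whole disc, and so it is negative where $B<0$. This contradicts $u\ge|\Re\ell|$. Therefore $C_{KdS}>0$. $\square$
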